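\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\uin}{u^{\mathrm{in}}}
\newcommand{\usc}{u^{\mathrm{sc}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Uniqueness in multi-frequency inverse backscattering for three-dimensional penetrable obstacles of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proven that a penetrable obstacle in $\R^3$ is uniquely determined by its backscattering data, known for an open set of directions and an interval of wave numbers. The obstacle is any bounded domain with a connected $C^2$ boundary. No convexity, non-trapping or smallness condition is imposed. If the unknown refractive index is constant or analytic, then it is determined as well. The shape is still determined if the index is analytic only near the boundary, across which it jumps, and is an arbitrary bounded uniformly positive function further inside. Both plane waves and point sources located on a sphere are treated. The nonlinear problem is reduced to an overdetermined problem for a linear elliptic equation. Next, two obstacles with the same data are shown to share a piece of boundary. Finally, that equation is used to continue the common piece over the entire boundary.
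\end{abstract}

\section{Introduction and the statement of the problems}
\label{sec 1}

In this paper, we establish global uniqueness for two inverse backscattering problems for the Helmholtz equation in three dimensions. In a backscattering experiment, a single device emits a wave, records the echo and then moves to its next position. This is the usual arrangement in sonar and in pulse-echo ultrasound. The question is whether such echoes determine a penetrable body, including the parts of its surface that cannot be seen from outside.

Let $\Omega$ be the open unit ball of $\R^3$ and $\Sph=\partial\Omega$. The choice of the radius only fixes the unit of length. We call a pair $(D,n)$ an \emph{admissible medium} if the following conditions hold.

\begin{enumerate}
\item The set $D$ is a nonempty finite union of domains with disjoint closures, and $\overline D\subset\Omega$. Each of these domains has a connected boundary of class $C^1$ and lies locally on one side of it.

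\item The refractive index $n\in L^\infty(\R^3)$ is real valued, and
\begin{equation}
\operatorname*{ess\,inf}_{\R^3} n>0,\qquad n(x)=1\quad\mbox{for }x\in\R^3\setminus D. \label{1.1}
\end{equation}

\item There are an open set $V\supset\partial D$ and a real analytic function $a$ on $V$ such that
\begin{equation}
n(x)=1+a(x)\quad\mbox{for }x\in V\cap D,\qquad a(x)\neq0\quad\mbox{for }x\in\partial D. \label{1.2}
\end{equation}
\end{enumerate}

The basic example is the homogeneous obstacle $n=1+a\chi_D$. Here $\chi_D$ is the characteristic function of $D$, and $a>-1$ is a nonzero constant. In general, $n$ may be discontinuous away from $\partial D$, and $n-1$ may change sign there. Thus, the obstacle may contain cavities and penetrable inclusions.

For $\theta\in\Sph$ and a wave number $k>0$, we consider incident waves of two kinds:
\begin{align}
\uin(x,\theta,k)&=e^{\ii k\varphi_\theta(x)}, & \varphi_\theta(x)&=\theta\cdot x, \label{1.3}\\
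\uin(x,\theta,k)&=\frac{e^{\ii k\varphi_\theta(x)}}{4\pi\varphi_\theta(x)}, & \varphi_\theta(x)&=|x-\theta|. \label{1.4}
\end{align}
The first is the plane wave with the direction $\theta$. The second is generated by a point source at $\theta$. The total field is $u=\uin+\usc$, where $\usc\in H^2_{\rm loc}(\R^3)$ solves
\begin{gather}
\Delta\usc+k^2n\,\usc=-k^2(n-1)\uin\quad\mbox{in }\R^3, \label{1.5}\\
\partial_{|x|}\usc-\ii k\usc=o(|x|^{-1}),\quad |x|\to\infty. \label{1.6}
\end{gather}
This problem is uniquely solvable by Rellich's lemma, unique continuation and the Fredholm alternative, see \cite[Chapter 8]{ColtonKress} and, for bounded measurable coefficients, \cite[Section 3.1]{HZZZ}. The far field pattern $u^\infty$ is defined by
\[
\usc(r\omega,\theta,k)=\frac{e^{\ii kr}}{r}\,u^\infty(\omega,\theta,k)+O(r^{-2}),\quad r\to\infty,\ \omega\in\Sph.
\]
Fix a nonempty open set $\Theta\subset\Sph$ and numbers $0<\underline k<\overline k$.

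\begin{problem}[Backscattering of plane waves]\label{P1}
Let $(D,n)$ be admissible and let the incident wave be \eqref{1.3}. Determine $D$, and also $n$ if it is analytic in $D$, from the function
\begin{equation}
u^\infty(-\theta,\theta,k),\quad \theta\in\Theta,\ k\in(\underline k,\overline k). \label{1.7}
\end{equation}
\end{problem}

\begin{problem}[Backscattering of spherical waves]\label{P2}
Let $(D,n)$ be admissible and let the incident wave be \eqref{1.4}. Determine $D$, and also $n$ if it is analytic in $D$, from the function
\begin{equation}
\usc(\theta,\theta,k),\quad \theta\in\Theta,\ k\in(\underline k,\overline k). \label{1.8}
\end{equation}
\end{problem}

\begin{remark}
If every incident direction is combined with every direction of observation, then uniqueness for penetrable obstacles is classical \cite{Isakov1990,KirschKress}. Those proofs start from Rellich's lemma, which shows that two media with the same data have the same exterior fields. This step is unavailable here, since \eqref{1.7} and \eqref{1.8} contain only one number for each scattered field.
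\end{remark}

Uniqueness in inverse backscattering is a long-standing question. For the Schr\"odinger equation, generic results were obtained in \cite{EskinRalston,Stefanov}, and potentials whose difference is angularly controlled were treated in \cite{RU2014,RU2015}. A variable refractive index brings a further difficulty, because the rays are unknown. Stefanov and Uhlmann \cite{StefanovUhlmann} proved uniqueness for smooth sound speeds close to a constant. Guo and Liu \cite{GuoLiu} recently obtained a local result for contrasts that differ by a polynomial of degree at most one. Data at one frequency give a convex subset of the convex hull of the scatterer \cite{HKS}.

The closest results for obstacles concern the convex part of the boundary. Majda and Taylor \cite{MajdaTaylor} used high frequency asymptotics to recover the convex hull of a smooth transparent obstacle. Ikehata \cite{Ikehata} found the distance from the source to a penetrable obstacle from time dependent backscattering data. For impenetrable obstacles, certain analytic boundaries were determined in \cite{Christiansen}, and convex ones in \cite{LiLiu,LiLiuShi}. Hu, Zhang, Zheng and Zou \cite{HZZZ} studied both \eqref{1.7} and \eqref{1.8} for the Schr\"odinger equation. They determined the support of the potential when this support is convex and the potential has a fixed sign near its boundary. As far as we know, Problems \ref{P1} and \ref{P2} have remained open for a general non-convex body, even for a homogeneous one with a known refractive index.

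We prove uniqueness in both problems for all connected obstacles with a $C^2$ boundary, see Theorem \ref{thm main}. The obstacle may have any genus and arbitrarily deep hollows, it may trap rays, and its contrast may be large. For an obstacle with several components, we determine each component that does not lie in the convex hull of the others. The proof has three ingredients:

\begin{enumerate}
\item Elimination of the unknown wave fields by continuing the data to $k=0$. The difference of two refractive indices becomes the source term of an elliptic equation that has a compactly supported solution $w$. In Problem \ref{P2}, this equation comes from hyperbolic geometry.

\item A two-sided estimate of the total field for imaginary $k$. It shows that the two media coincide, and that $w$ vanishes, near one boundary point.

\item A continuation theorem. It shows that $w$ then vanishes near the entire connected boundary. No rays are involved in this step, which is why the shape is unrestricted.
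\end{enumerate}

The use of the zero frequency limit to obtain a linear equation goes back to Lavrentiev \cite{Lavrentiev}, and the harmonic exponentials in item 1 are those of Calder\'on \cite{Calderon}. Item 2 is a form of the enclosure method \cite{Ikehata}; imaginary wave numbers and a sign condition are combined in a similar way in \cite{HZZZ}. Item 3 belongs to the theory of inverse potential problems for contact bodies, due to Prilepko \cite{Prilepko} and Isakov \cite{Isakov1972}, see also \cite{IsakovBook}. We need a local statement with no assumption on how the two bodies intersect, and we prove it in full. The lower bound in that proof is an adaptation of Caffarelli's nondegeneracy argument for free boundaries \cite{Caffarelli}, see also \cite{CKS}.

Section \ref{sec 2} contains the reduction to an elliptic equation. In Section \ref{sec 3}, we find a common piece of the two boundaries. The continuation theorem is proven in Section \ref{sec 4}. In Section \ref{sec 5}, we state and prove the uniqueness theorem.

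\section{Elimination of the wave fields in Problems \ref{P1} and \ref{P2}}
\label{sec 2}

From now on, $(D_1,n_1)$ and $(D_2,n_2)$ are two admissible media. The subscript $j=1,2$ indicates the medium to which an object belongs. Denote
\[
m_j=n_j-1,\qquad f=n_1-n_2.
\]
Fix $r_0\in(0,1)$ such that the ball $\Omega_0=\{|x|<r_0\}$ contains $\overline D_1\cup\overline D_2$. We say that the media \emph{have the same data} if their functions \eqref{1.7} coincide, in the case of Problem \ref{P1}, or their functions \eqref{1.8} coincide, in the case of Problem \ref{P2}. Accordingly, $\uin$ and $\varphi_\theta$ are given by \eqref{1.3} or by \eqref{1.4}.

\subsection{Analytic continuation of the data}

For $k\in\C$ and $v\in L^2(\Omega_0)$, let
\[
(G_kv)(x)=\int_{\Omega_0}\frac{e^{\ii k|x-\xi|}}{4\pi|x-\xi|}\,v(\xi)\,d\xi .
\]
Problem \eqref{1.5}, \eqref{1.6} is equivalent to the Lippmann--Schwinger equation
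\begin{equation}
u_j=\uin+k^2G_k(m_ju_j). \label{2.1}
\end{equation}
The operators $k^2G_km_j$ are compact on $L^2(\Omega_0)$, depend holomorphically on $k\in\C$ and vanish at $k=0$. By the analytic Fredholm theorem, the set $Z$ of those $k$ for which at least one of the two operators $I-k^2G_km_j$ is not invertible is closed and discrete. It contains no $k\geq0$.

The set $Z$ also contains no point $k=\ii\kappa$ with $\kappa>0$. Indeed, suppose that $v=-\kappa^2G_{\ii\kappa}(m_jv)$ in $\Omega_0$. The right hand side extends $v$ to a solution in $H^2(\R^3)$ of $-\Delta v+\kappa^2n_jv=0$. Multiplying by $\overline v$ and integrating, we get $v=0$ by \eqref{1.1}.

For $k\notin Z$, we define $u_j(x,\theta,k)$ by \eqref{2.1}, first in $\Omega_0$ and then in $\R^3$. We also set
\begin{equation}
\mathcal B_j(v,k)=\int_{\Omega_0}m_j\,v\,(I-k^2G_km_j)^{-1}v\,dx,\qquad
b_j(\theta,k)=\mathcal B_j\big(\uin(\cdot,\theta,k),k\big). \label{2.2}
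\end{equation}
By \eqref{2.1}, the function \eqref{1.7} equals $k^2b_j/(4\pi)$, and the function \eqref{1.8} equals $k^2b_j$.

\begin{proposition}\label{prop id}
Suppose that the two media have the same data. Then, for all $\theta\in\Sph$ and $k\in\C\setminus Z$, we have $b_1(\theta,k)=b_2(\theta,k)$ and
\begin{equation}
\int_{\Omega_0}f(x)\,u_1(x,\theta,k)\,u_2(x,\theta,k)\,dx=0. \label{2.3}
\end{equation}
\end{proposition}

\begin{proof}
Since $r_0<1$, the function $\uin(\cdot,\theta,k)\in L^2(\Omega_0)$ is real analytic in $\theta\in\Sph$ and entire in $k$. Hence, $b_j$ is real analytic in $\theta$ and holomorphic in $k\in\C\setminus Z$. The sets $\Sph$ and $\C\setminus Z$ are connected. Continuing first in $\theta$ and then in $k$, we obtain $b_1=b_2$. Next, \eqref{2.1} gives
\begin{align*}
b_1&=\int_{\Omega_0}m_1u_1\big(u_2-k^2G_k(m_2u_2)\big)\,dx,\\
b_2&=\int_{\Omega_0}m_2u_2\big(u_1-k^2G_k(m_1u_1)\big)\,dx.
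\end{align*}
The kernel of $G_k$ is symmetric. Therefore, subtraction yields \eqref{2.3}.
\end{proof}

\subsection{An overdetermined elliptic problem}

Introduce two real analytic functions $c$ and $\mu>0$ on $\Omega$ by
\begin{align*}
c(x)&=0, & \mu(x)&=1 &&\mbox{in Problem \ref{P1}},\\
c(x)&=(1-|x|^2)^{-2}, & \mu(x)&=(1-|x|^2)^{-1/2} &&\mbox{in Problem \ref{P2}}.
\end{align*}
Since $c$ is analytic, every solution of $\Delta w+cw=0$ in an open subset of $\Omega$ is analytic there.

\begin{theorem}\label{thm w}
Suppose that the two media have the same data. Then there exists a real valued function $w\in C^1(\Omega)$ such that, in the sense of distributions,
\begin{align}
\Delta w+cw&=\mu f &&\mbox{in }\Omega, \label{2.4}\\
w&=0 &&\mbox{in }\Omega\setminus\Omega_0. \label{2.5}
\end{align}
\end{theorem}

\begin{proof}
\textbf{The case of Problem \ref{P1}.} Let $\omega,\eta\in\Sph$ be orthogonal and let $\kappa>0$. For $t\in\C$, put $\zeta(t)=\kappa(\omega\cos t+\eta\sin t)$. The two functions
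\[
t\mapsto\mathcal B_j\big(e^{\zeta(t)\cdot x},\ii\kappa\big),\quad j=1,2,
\]
are entire. For real $t$, they equal $b_j(-\zeta(t)/\kappa,\ii\kappa)$. By Proposition \ref{prop id}, they coincide for all $t\in\C$.

Fix $s>0$ and choose $t$ so that $e^{-\ii t}=s/\kappa$. Then
\[
\zeta(t)=\frac s2(\omega+\ii\eta)+\frac{\kappa^2}{2s}(\omega-\ii\eta).
\]
Let $\kappa\to0$. The vector $\zeta(t)$ tends to $s(\omega+\ii\eta)/2$, and the inverse operator in \eqref{2.2} tends to $I$ in norm. Hence,
\[
\int_{\Omega_0}f(x)\,e^{s(\omega+\ii\eta)\cdot x}\,dx=0\quad\mbox{for all }s>0.
\]
Expanding in powers of $s$, we obtain
\begin{equation}
\int_{\Omega_0}f(x)\big((\omega+\ii\eta)\cdot x\big)^\ell\,dx=0,\quad \ell=0,1,2,\dots \label{2.6}
\end{equation}

For $A>0$ and $B\in\R$, the mean value of $(A-\ii B\cos t)^{-1}$ over $t\in(0,2\pi)$ is $(A^2+B^2)^{-1/2}$. Thus, for $r>r_0$ and $x\in\Omega_0$,
\[
\frac1{|r\omega-x|}=\frac1{2\pi}\int\frac{d\eta}{r-(\omega+\ii\eta)\cdot x}
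=\sum_{\ell=0}^\infty\frac1{2\pi r^{\ell+1}}\int\big((\omega+\ii\eta)\cdot x\big)^\ell\,d\eta,
\]
where $\eta$ runs over the unit circle orthogonal to $\omega$. The series converges uniformly, since $|(\omega+\ii\eta)\cdot x|\leq r_0$. By \eqref{2.6}, the Newtonian potential $w=-G_0f$ vanishes for $|x|>r_0$. Since $f$ is bounded, $w\in C^1(\R^3)$. Also, $\Delta w=f$.

\vspace{4pt}\noindent
\textbf{The case of Problem \ref{P2}.} At $k=0$, identity \eqref{2.3} reads
\begin{equation}
\int_{\Omega_0}\frac{f(x)}{|x-\theta|^2}\,dx=0\quad\mbox{for all }\theta\in\Sph. \label{2.7}
\end{equation}
Denote $\varrho=1-|x|^2$, $v=|x-\theta|^{-2}$ and $\psi_\theta=\varrho^{1/2}v$. We claim that
\begin{equation}
\Delta\psi_\theta+c\,\psi_\theta=0\quad\mbox{in }\Omega. \label{2.8}
\end{equation}
This is a form of the classical fact that the Poisson kernel $\varrho v$ of the hyperbolic ball is an eigenfunction of the hyperbolic Laplacian \cite{Helgason}. To check it directly, note that $2x\cdot(x-\theta)=|x-\theta|^2-\varrho$. Hence,
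\begin{gather*}
\Delta v=2v^2,\qquad \Delta\varrho^{1/2}=-2\varrho^{-1/2}-\varrho^{-3/2},\\
2\nabla\varrho^{1/2}\cdot\nabla v=4\varrho^{-1/2}v^2\,x\cdot(x-\theta)=2\varrho^{-1/2}v-2\varrho^{1/2}v^2 .
\end{gather*}
These formulas give $\Delta\psi_\theta=-\varrho^{-3/2}v$, which is \eqref{2.8}.

Consider the Dirichlet problem
\[
\Delta w+cw=\mu f\quad\mbox{in }\Omega_0,\qquad w=0\quad\mbox{on }\partial\Omega_0.
\]
For a fixed $\theta$, the function $\psi_\theta$ is smooth and positive on $\overline\Omega_0$. By \eqref{2.8}, the substitution $w=\psi_\theta\widetilde w$ turns the equation into $\operatorname{div}(\psi_\theta^2\nabla\widetilde w)=\psi_\theta\mu f$. Therefore, the problem has a unique solution. By elliptic regularity, $w\in W^{2,p}(\Omega_0)$ for all $p<\infty$, so that $w\in C^1(\overline\Omega_0)$. Green's formula, \eqref{2.7} and \eqref{2.8} imply that
\[
\int_{\partial\Omega_0}\psi_\theta\,\partial_\nu w\,dS=\int_{\Omega_0}\psi_\theta\,\mu f\,dx=0\quad\mbox{for all }\theta\in\Sph.
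\]
In other words,
\begin{equation}
\int_{\Sph}F(\theta\cdot\omega)\,\partial_\nu w(r_0\omega)\,d\omega=0,\qquad F(t)=\frac1{1+r_0^2-2r_0t}. \label{2.9}
\end{equation}
By the Funk--Hecke and Rodrigues formulas, the integral operator in \eqref{2.9} multiplies spherical harmonics of degree $\ell$ by
\[
2\pi\int_{-1}^1F(t)P_\ell(t)\,dt=\frac{2\pi}{2^\ell\ell!}\int_{-1}^1F^{(\ell)}(t)(1-t^2)^\ell\,dt>0,
\]
where $P_\ell$ is the Legendre polynomial. Hence, $\partial_\nu w=0$ on $\partial\Omega_0$. The extension of $w$ by zero satisfies \eqref{2.4} and \eqref{2.5}.
\end{proof}

\begin{remark}
Theorem \ref{thm w} alone does not give uniqueness. For instance, two concentric homogeneous balls with the same value of $\int(n-1)\,dx$ have the same exterior Newtonian potential. The missing information is taken from large imaginary wave numbers.
\end{remark}

\section{A common piece of the two boundaries}
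\label{sec 3}

Fix numbers $0<\alpha\leq1\leq\gamma$ such that $\alpha^2\leq n_j\leq\gamma^2$ almost everywhere, $j=1,2$. Define the arrival times
\[
\tau_j(\theta)=\min_{\overline D_j}\varphi_\theta,\qquad \tau(\theta)=\min\{\tau_1(\theta),\tau_2(\theta)\}.
\]

\subsection{A two-sided estimate of the total field}

\begin{proposition}\label{prop est}
There exists a constant $C=C(\alpha,\gamma,r_0)\geq1$ such that
\begin{equation}
C^{-1}e^{-\gamma\kappa(\varphi_\theta(x)-\tau(\theta))}\leq e^{\kappa\tau(\theta)}u_j(x,\theta,\ii\kappa)\leq Ce^{-\alpha\kappa(\varphi_\theta(x)-\tau(\theta))} \label{3.1}
\end{equation}
for all $x\in\overline D_1\cup\overline D_2$, $\theta\in\Sph$, $\kappa>0$ and $j=1,2$.
\end{proposition}

\begin{proof}
We fix $\theta$ and $\kappa$ and omit them from the notation. By \eqref{2.1}, the function $u_j-\uin$ is real valued and belongs to $H^2(\R^3)$. In particular, it is bounded and continuous.

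\vspace{4pt}\noindent
\textbf{Step 1}. A comparison principle. Let $v\in H^2_{\rm loc}(\R^3)$ be bounded and satisfy $-\Delta v+\kappa^2n_jv\geq0$. We show that $v\geq0$. For $\varepsilon>0$, the function
\[
v_\varepsilon=v+\varepsilon\sum_{i=1}^3\cosh(\alpha\kappa x_i)
\]
satisfies the same differential inequality, since $n_j\geq\alpha^2$. Its negative part $v_\varepsilon^-$ has compact support. Testing the inequality with $v_\varepsilon^-$, we obtain
\[
\int_{\R^3}\big(|\nabla v_\varepsilon^-|^2+\kappa^2n_j(v_\varepsilon^-)^2\big)\,dx\leq0.
\]
Thus, $v_\varepsilon\geq0$. It remains to let $\varepsilon\to0$.

\vspace{4pt}\noindent
\textbf{Step 2}. Comparison functions. For $\lambda>0$, set
\[
q_\lambda(t)=\begin{cases}
e^{-\kappa t}+\dfrac{1-\lambda}{1+\lambda}\,e^{\kappa t}, & t\leq0,\\[8pt]
\dfrac2{1+\lambda}\,e^{-\lambda\kappa t}, & t\geq0.
\end{cases}
\]
This function is positive and belongs to $C^1(\R)$. Define
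\[
U_\lambda=e^{-\kappa\tau}q_\lambda(\varphi-\tau)\ \mbox{ in Problem \ref{P1}},\qquad
U_\lambda=\frac{q_\lambda(\varphi-\tau)}{4\pi\varphi\,q_\lambda(-\tau)}\ \mbox{ in Problem \ref{P2}}.
\]
Let $N_\lambda=1$ in $\{\varphi<\tau\}$ and $N_\lambda=\lambda^2$ in $\{\varphi\geq\tau\}$. Then $\Delta U_\lambda=\kappa^2N_\lambda U_\lambda$, except at the source point in Problem \ref{P2}. Near that point, $U_\lambda-\uin$ is a multiple of the smooth function $\sinh(\kappa\varphi)/\varphi$. Hence, in both problems the function $U_\lambda-u_j$ is bounded, belongs to $H^2_{\rm loc}(\R^3)$ and satisfies
\[
(-\Delta+\kappa^2n_j)(U_\lambda-u_j)=\kappa^2(n_j-N_\lambda)U_\lambda\quad\mbox{in }\R^3.
\]
The right hand side vanishes in $\{\varphi<\tau\}$, where $n_j=1$. Elsewhere, it is nonnegative for $\lambda=\alpha$ and nonpositive for $\lambda=\gamma$. By Step 1,
\[
U_\gamma\leq u_j\leq U_\alpha .
\]
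Since $\varphi\geq\tau$ on $\overline D_1\cup\overline D_2$, this proves \eqref{3.1} for Problem \ref{P1}. For Problem \ref{P2}, we also use that $1-r_0\leq\varphi\leq2$ in $\Omega_0$ and that, because $\tau>0$,
\[
\big|e^{-\kappa\tau}q_\lambda(-\tau)-1\big|\leq\frac{|1-\lambda|}{1+\lambda}<1. \qedhere
\]
\end{proof}

For $\theta\in\Sph$ and $\delta>0$, consider the nonempty open set
\[
\Pi(\theta,\delta)=\{x\in D_1\cup D_2:\ \varphi_\theta(x)<\tau(\theta)+\delta\}.
\]

\begin{corollary}\label{cor sign}
Suppose that the two media have the same data. Then there is no set $\Pi(\theta,\delta)$ in which $f>0$ almost everywhere, and none in which $f<0$ almost everywhere.
\end{corollary}

\begin{proof}
Suppose that $\Pi=\Pi(\theta,\delta)$ is such a set. Let $\Pi'=\Pi(\theta,\alpha\delta/(2\gamma))\subset\Pi$. Recall that $f=0$ outside $D_1\cup D_2$. By \eqref{2.3} with $k=\ii\kappa$ and by \eqref{3.1},
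\begin{align*}
C^{-2}e^{-\alpha\kappa\delta}\int_{\Pi'}|f|\,dx
&\leq e^{2\kappa\tau}\Big|\int_\Pi fu_1u_2\,dx\Big|
=e^{2\kappa\tau}\Big|\int_{(D_1\cup D_2)\setminus\Pi}fu_1u_2\,dx\Big|\\
&\leq C^2e^{-2\alpha\kappa\delta}\|f\|_{L^1(\Omega)}.
\end{align*}
Letting $\kappa\to\infty$, we find that $f=0$ almost everywhere in $\Pi'$. This is a contradiction.
\end{proof}

\subsection{The points of first arrival}

In this subsection, $\nabla_\theta$ is the gradient on $\Sph$.

\begin{lemma}\label{lem tau}
The function $\tau_j$ is Lipschitz on $\Sph$. It is differentiable at $\theta$ if and only if $\varphi_\theta$ has exactly one minimum point on $\overline D_j$. In that case, the minimum point is determined by $\theta$, $\tau_j(\theta)$ and $\nabla_\theta\tau_j(\theta)$.
\end{lemma}

\begin{proof}
The function $\varphi_\theta(x)$ is smooth on $\Sph\times\overline\Omega_0$, so $\tau_j$ is Lipschitz. For each $\theta$, the map
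\begin{equation}
x\mapsto\big(\varphi_\theta(x),\nabla_\theta\varphi_\theta(x)\big) \label{3.2}
\end{equation}
is injective on $\Omega$. Indeed, let $x'=x-(x\cdot\theta)\theta$. In case \eqref{1.3}, we have $x'=\nabla_\theta\varphi_\theta$ and $x\cdot\theta=\varphi_\theta$. In case \eqref{1.4}, we have $x'=-\varphi_\theta\nabla_\theta\varphi_\theta$ and $x\cdot\theta=1-(\varphi_\theta^2-|x'|^2)^{1/2}$.

Suppose that $\tau_j$ is differentiable at $\theta$, and let $x$ be any minimum point. The function $\eta\mapsto\varphi_\eta(x)-\tau_j(\eta)$ is nonnegative and vanishes at $\theta$. Hence, the map \eqref{3.2} sends $x$ to $(\tau_j(\theta),\nabla_\theta\tau_j(\theta))$. This determines $x$.

Conversely, let $x$ be the only minimum point of $\varphi_\theta$, and let $x_\eta$ be any minimum point of $\varphi_\eta$. By compactness, $x_\eta\to x$ as $\eta\to\theta$. The differentiability at $\theta$ now follows from
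\[
\varphi_\eta(x_\eta)-\varphi_\theta(x_\eta)\leq\tau_j(\eta)-\tau_j(\theta)\leq\varphi_\eta(x)-\varphi_\theta(x). \qedhere
\]
\end{proof}

We call a connected component $E$ of $D_1$ \emph{exposed} if it is not contained in the closed convex hull of $D_1\setminus E$. If $D_1$ is connected, then $D_1$ itself is exposed.

Near a boundary point, we use Cartesian coordinates $x=(y,z)\in\R^2\times\R$ centered at this point, with the $z$ axis along the outward normal $\nu$. Denote $Q_\rho=\{|y|<\rho,\ |z|<\rho\}$. For small $\rho$, the obstacle is given in $Q_\rho$ by $z<h(y)$, where $h\in C^1$, $h(0)=0$, $\nabla h(0)=0$ and $|h(y)|\leq|y|/4$.

\begin{theorem}\label{thm piece}
Suppose that the two media have the same data and that $\partial D_1$ is of class $C^2$. Let $w$ be the function of Theorem \ref{thm w}, and let $E$ be an exposed component of $D_1$. Then some point $x_*\in\partial E$ has a neighborhood $U$ such that
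\begin{equation}
D_1\cap U=D_2\cap U,\qquad w=0\quad\mbox{in }U. \label{3.3}
\end{equation}
\end{theorem}

\begin{proof}
\textbf{Step 1}. We show that $\tau_1=\tau_2$. Suppose that the open set $\{\tau_1<\tau_2\}$ is nonempty. By Rademacher's theorem and Lemma \ref{lem tau}, it contains a $\theta$ for which $\varphi_\theta$ has only one minimum point $x$ on $\overline D_1$. Since $\nabla_x\varphi_\theta\neq0$, we have $x\in\partial D_1$. For small $\delta$, the set $\Pi(\theta,\delta)$ does not meet $D_2$ and lies in an arbitrarily small neighborhood of $x$. Hence, $f=a_1$ in this set. As $a_1(x)\neq0$, this contradicts Corollary \ref{cor sign}. The set $\{\tau_2<\tau_1\}$ is empty for the same reason.

\vspace{4pt}\noindent
\textbf{Step 2}. We find an open piece of $\partial E$ that consists of points of first arrival. There is a point $o\in\R^3$ such that a point $x_*$ of $\overline D_1$ farthest from $o$ belongs to $\partial E$. If $E=D_1$, then any $o$ will do. Otherwise, since $E$ is exposed, there is $\omega\in\Sph$ such that
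\[
\sup_{x\in E}\omega\cdot x>\sup_{x\in D_1\setminus E}\omega\cdot x .
\]
We then take $o=-L\omega$ with large $L$, because $|x-o|=L+\omega\cdot x+O(1/L)$ in $\Omega$.

The set $\overline D_1$ lies in a closed ball whose boundary passes through $x_*$. Hence, $x_*$ is the only maximum point of $\xi\mapsto\nu(x_*)\cdot\xi$ on $\overline D_1$. Moreover, in a small cylinder $Q'$ centered at $x_*$, the set $D_1$ is given by $z<h(y)$, where $h\in C^2$ has a negative definite Hessian.

Let $x\in\partial E$ be close to $x_*$. By compactness, all maximum points of $\xi\mapsto\nu(x)\cdot\xi$ on $\overline D_1$ lie in $Q'$. Since $h$ is strictly concave,
\begin{equation}
\nu(x)\cdot\xi<\nu(x)\cdot x\quad\mbox{for all }\xi\in\overline D_1\setminus\{x\}. \label{3.4}
\end{equation}
Choose a cylinder $Q=Q_\rho\subset Q'$ such that \eqref{3.4} holds for all $x\in\Sigma=\partial D_1\cap Q$.

For $x\in\Sigma$, put $\theta(x)=-\nu(x)$ in Problem \ref{P1}. In Problem \ref{P2}, let $\theta(x)$ be the point where the ray $\{x+s\nu(x):s>0\}$ meets $\Sph$. Then $x$ is the only minimum point of $\varphi_{\theta(x)}$ on $\overline D_1$. In the first case, this is \eqref{3.4}. In the second case, \eqref{3.4} gives
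\[
|\theta(x)-\xi|\geq\nu(x)\cdot(\theta(x)-\xi)>\nu(x)\cdot(\theta(x)-x)=|\theta(x)-x|.
\]

\vspace{4pt}\noindent
\textbf{Step 3}. We show that the obstacles coincide near $x_*$. Let $x\in\Sigma$. By Steps 1 and 2 and Lemma \ref{lem tau}, the function $\tau_2=\tau_1$ is differentiable at $\theta(x)$, and $x$ is also the only minimum point of $\varphi_{\theta(x)}$ on $\overline D_2$. Hence, $x\in\partial D_2$, and both obstacles have the outward normal $-\nabla\varphi_{\theta(x)}$ at $x$.

Thus, after decreasing $\rho$, the set $D_2\cap Q$ is given by $z<h_2(y)$ in the same coordinates. The graph of $h_2$ contains the graph $\Sigma$ of $h$. Therefore, $h_2=h$ and $D_1\cap Q=D_2\cap Q$. We may also assume that $Q\subset\Omega\cap V_1\cap V_2$. Then
\begin{equation}
f=g\,\chi_{D_1}\quad\mbox{in }Q,\qquad g=a_1-a_2 . \label{3.5}
\end{equation}

\vspace{4pt}\noindent
\textbf{Step 4}. We show that $g=0$ in $Q$. Suppose the contrary. If all derivatives $\partial_z^\ell g$, $\ell\geq0$, vanished on $\Sigma$, then the analytic function $g$ would vanish on every vertical segment of $Q$. Hence, there is a smallest $\ell\geq0$ such that $\partial_z^\ell g(x)\neq0$ at some point $x\in\Sigma$. By Taylor's formula,
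\[
g(y,z)=\frac{(z-h(y))^\ell}{\ell!}\,\partial_z^\ell g(y,\widetilde z)
\]
for some $\widetilde z$ between $z$ and $h(y)$. Thus, $g$ is strictly positive or strictly negative in the part of $D_1$ near $x$.

The point $x$ is the only minimum point of $\varphi_{\theta(x)}$ on $\overline D_1\cup\overline D_2$. Therefore, $\Pi(\theta(x),\delta)$ lies in that part of $D_1$ when $\delta$ is small. By \eqref{3.5}, this contradicts Corollary \ref{cor sign}.

\vspace{4pt}\noindent
\textbf{Step 5}. We show that $w=0$ in $Q$. Let $\theta=\theta(x_*)$ and
\[
K=\{x\in\Omega:\ \varphi_\theta(x)<\tau(\theta)\}.
\]
This set is open and convex, and it does not meet $D_1\cup D_2$. It meets $Q$. It also contains points arbitrarily close to $\Sph$, namely, near $-\theta$ in Problem \ref{P1} and near $\theta$ in Problem \ref{P2}. By Step 4, $f=0$ in the connected open set $K\cup Q$. Hence, $w$ is analytic there by \eqref{2.4}. Now \eqref{2.5} implies that $w=0$ in $K\cup Q$. Thus, \eqref{3.3} holds with $U=Q$.
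\end{proof}

\section{A continuation theorem for the boundary}
\label{sec 4}

In this section, we use only equation \eqref{2.4}. If two $C^1$ surfaces separate after having coincided, then they do so tangentially, and the region between them is thin. We first show that such a region cannot carry a solution of \eqref{2.4} that vanishes on both sides of it. Denote $B_\rho=\{|x|<\rho\}$ and
\[
T=\{(y,z)\in\R^2\times\R:\ |z|\leq|y|/4\}.
\]

\begin{lemma}\label{lem thin}
Let $S\subset B_\rho\cap T$ be an open set, and let $w\in C^1(B_\rho)\cap C^3(S)$ be real valued. Suppose that, for some constants $\sigma,M>0$,
\begin{equation}
\nabla w=0\ \mbox{ in }B_\rho\setminus S,\qquad |\Delta w|\geq\sigma\ \mbox{ and }\ |\nabla\Delta w|\leq M\ \mbox{ in }S. \label{4.1}
\end{equation}
Then $0\notin\overline S$.
\end{lemma}

The set $S$ may have infinitely many components, and $\Delta w$ may have different signs in different components.

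\begin{proof}
The origin is not an interior point of $T$. Hence, $0\notin S$ and $\nabla w(0)=0$. The function $W=|\nabla w|^2$ is continuous in $B_\rho$ and vanishes outside $S$. In $S$, we have
\[
\Delta W=2|\nabla^2w|^2+2\nabla w\cdot\nabla\Delta w\geq\frac23\sigma^2-2M|\nabla w|.
\]
Therefore, there is $\rho_1\in(0,\rho)$ such that
\begin{equation}
\Delta W\geq\sigma^2/3\quad\mbox{in }S\cap B_{\rho_1}. \label{4.2}
\end{equation}

\vspace{4pt}\noindent
\textbf{Step 1}. Estimate of $W$ from above. Let $H(y,z)=|y|^4-8|y|^2z^2$. Then
\[
\Delta H=-32z^2\leq0\quad\mbox{in }\R^3,\qquad \frac14|x|^4\leq\frac12|y|^4\leq H\leq|x|^4\quad\mbox{in }T.
\]
Choose $A>0$ such that $W\leq A\rho_1^4/4$ on $\partial B_{\rho_1}$. The function $W-AH$ is subharmonic in $S\cap B_{\rho_1}$ and continuous on the closure of this set. Each boundary point of this set belongs to $T$, and either it lies on $\partial B_{\rho_1}$ or $W$ vanishes at it. In both cases, $W-AH\leq0$ at that point. By the maximum principle,
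\begin{equation}
W(x)\leq A|x|^4\quad\mbox{for all }x\in B_{\rho_1}. \label{4.3}
\end{equation}

\vspace{4pt}\noindent
\textbf{Step 2}. Estimate of $W$ from below. Let $p\in S$ and $r=|p|<\rho_1/2$. Denote $S_p=S\cap\{|x-p|<r\}$. By \eqref{4.2}, the function
\[
W(x)-\frac{\sigma^2}{18}|x-p|^2
\]
is subharmonic in $S_p$. It is nonnegative at $p$. Hence, it is nonnegative at some point $\xi\in\partial S_p$. Since $\xi\neq p$, we have $W(\xi)>0$, and so $\xi\in S$. A boundary point of $S_p$ that lies in $S$ satisfies $|\xi-p|=r$. In particular, $|\xi|\leq2r$. By \eqref{4.3},
\[
\frac{\sigma^2}{18}r^2\leq W(\xi)\leq16Ar^4 .
\]
Thus, $|p|^2\geq\sigma^2/(288A)$ for every $p\in S\cap B_{\rho_1/2}$. This proves the lemma.
\end{proof}

\begin{theorem}[Continuation along the boundary]\label{thm cont}
Let $(D_1,n_1)$ and $(D_2,n_2)$ be admissible media, and let $w\in C^1(\Omega)$ be a real valued solution of \eqref{2.4}. Let $E$ be a component of $D_1$. Suppose that \eqref{3.3} holds in a neighborhood $U$ of one point $x_*\in\partial E$. Then $E$ is a component of $D_2$, and $w=0$ in a neighborhood of $\partial E$.
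\end{theorem}

\begin{proof}
Let $\Gamma$ be the set of all points of $\partial D_1$ that have an open neighborhood $U$ with the property \eqref{3.3}. Then $x_*\in\Gamma\subset\partial D_1\cap\partial D_2$, and $\Gamma$ is relatively open in both $\partial D_1$ and $\partial D_2$. In Steps 1 and 2, we prove that $\Gamma$ is closed. Let $x_0\in\overline\Gamma$.

\vspace{4pt}\noindent
\textbf{Step 1}. The function $w$ vanishes above and below the two surfaces. The outward normals of $D_1$ and $D_2$ are continuous and coincide on $\Gamma$. Hence, they coincide at $x_0$. We can therefore use the same coordinates $(y,z)$, centered at $x_0$, for both obstacles. Choose a cylinder $Q=Q_\rho$ such that $\overline Q\subset\Omega\cap V_1\cap V_2$ and
\[
D_j\cap Q=\{(y,z)\in Q:\ z<h_j(y)\},\qquad |h_j(y)|\leq|y|/4,\quad j=1,2.
\]
Let $h_-=\min\{h_1,h_2\}$ and $h_+=\max\{h_1,h_2\}$. Consider the open sets
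\begin{gather*}
Q^-=Q\cap\{z<h_-(y)\},\qquad Q^+=Q\cap\{z>h_+(y)\},\\
S=Q\cap\{h_-(y)<z<h_+(y)\}.
\end{gather*}
The sets $Q^\pm$ are connected, since the functions $h_\pm$ are continuous and $|h_\pm|<\rho$. Also, $S\subset T$.

The cylinder $Q$ contains a point $p\in\Gamma$. Near $p$, we have $w=0$, and so $f=0$ by \eqref{2.4}. Thus, the analytic functions $a_1$ and $a_2$ coincide in a nonempty open subset of $Q$. Hence, they coincide in $Q$, and
\begin{equation}
f=a_1(\chi_{D_1}-\chi_{D_2})\quad\mbox{in }Q. \label{4.4}
\end{equation}
In particular, $f=0$ in $Q^\pm$, so that $w$ is analytic in these two sets. Each of them meets every neighborhood of $p$. Therefore, $w=0$ in $Q^+\cup Q^-$. Every point of $Q\setminus S$ lies in the closure of $Q^+\cup Q^-$, and $w\in C^1(\Omega)$. We conclude that
\begin{equation}
w=0,\quad\nabla w=0\quad\mbox{in }Q\setminus S. \label{4.5}
\end{equation}

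\vspace{4pt}\noindent
\textbf{Step 2}. The surfaces coincide near $x_0$. By \eqref{2.4} and \eqref{4.4},
\[
\Delta w=\pm\mu a_1-cw\quad\mbox{in }S,
\]
where the sign is constant in each component of $S$. Hence, $w$ is smooth in $S$. Since $w\in C^1(\overline Q)$, the function $\nabla\Delta w$ is bounded in $S$. Next, $a_1(x_0)\neq0$ by \eqref{1.2}, and $w(x_0)=0$ by \eqref{4.5}. Thus, $|\Delta w|$ is bounded from below by a positive constant in the part of $S$ near $x_0$.

We have verified \eqref{4.1} in a small ball centered at $x_0$. By Lemma \ref{lem thin}, a neighborhood of $x_0$ contains no point of $S$. If $h_1(y)\neq h_2(y)$, then $S$ contains the point $(y,(h_1(y)+h_2(y))/2)$, whose distance from $x_0$ is at most $2|y|$. Therefore, $h_1(y)=h_2(y)$ for small $|y|$. Together with \eqref{4.5}, this shows that $x_0\in\Gamma$.

\vspace{4pt}\noindent
\textbf{Step 3}. Conclusion. Let $E'$ be the component of $D_2$ such that $x_*\in\partial E'$. The sets $\partial E$ and $\partial E'$ are the connected components of $\partial D_1$ and $\partial D_2$ that contain $x_*$. The set $\Gamma$ is open and closed in both boundaries. Hence,
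\[
\partial E\cup\partial E'\subset\Gamma\subset\partial D_1\cap\partial D_2 .
\]
It follows that $\partial E=\partial E'$ and that $w=0$ near this surface. The domains $E$ and $E'$ intersect near $x_*$ and have the same boundary. Thus, $E\cap E'$ is nonempty, open and relatively closed in each of them. Therefore, $E=E'$.
\end{proof}

\section{The uniqueness theorem}
\label{sec 5}

We now combine the results of Sections \ref{sec 2}--\ref{sec 4}.

\begin{theorem}[Uniqueness]\label{thm main}
Let $(D_1,n_1)$ and $(D_2,n_2)$ be admissible media, and let $\partial D_1$ be of class $C^2$. Suppose that either their data \eqref{1.7} coincide or their data \eqref{1.8} coincide. Then the following statements hold.
\begin{enumerate}
\item Every exposed component $E$ of $D_1$ is a component of $D_2$, and $n_1=n_2$ almost everywhere in a neighborhood of $\partial E$.
\item If $D_1$ and $D_2$ are connected, then $D_1=D_2$.
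\item If $D_1$ and $D_2$ are connected and each $n_j$ is real analytic in $D_j$, then $n_1=n_2$ in $\R^3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $w$ be the function of Theorem \ref{thm w}. By Theorem \ref{thm piece}, the property \eqref{3.3} holds near a point of $\partial E$. By Theorem \ref{thm cont}, $E$ is a component of $D_2$, and $w=0$ near $\partial E$. Since $\mu>0$, equation \eqref{2.4} gives $f=0$ near $\partial E$. This proves the first statement.

If both obstacles are connected, we take $E=D_1$ and obtain $D_1=D_2$. Under the assumptions of the third statement, $f$ is analytic in the domain $D_1$ and vanishes in a nonempty open subset of it. Hence, $f=0$ in $D_1$. Outside $D_1$, both indices equal $1$.
\end{proof}

For homogeneous obstacles, the number of components need not be known in advance.

\begin{corollary}[Homogeneous obstacles]\label{cor hom}
Under the assumptions of Theorem \ref{thm main}, let $n_j=1+a_j\chi_{D_j}$, where $a_j>-1$ are nonzero constants. Suppose that $D_1$ is connected or, more generally, that all of its components are exposed. Then $D_1=D_2$ and $a_1=a_2$.
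\end{corollary}

\begin{proof}
By Theorem \ref{thm main}, $a_1=a_2$ and every component of $D_1$ is a component of $D_2$. Hence, the set $D_2\setminus D_1$ is open, and $f=-a_1\chi_{D_2\setminus D_1}$. At $k=0$, identity \eqref{2.3} becomes
\[
a_1\int_{D_2\setminus D_1}\big(\uin(x,\theta,0)\big)^2\,dx=0.
\]
The integrand is positive. Therefore, $D_2\setminus D_1$ is empty.
\end{proof}

\begin{remark}
The jump in \eqref{1.2} and the analyticity of $n$ near $\partial D$ are essential for our proof. Thus, Theorem \ref{thm main} does not settle the backscattering problem for a general smooth refractive index. It makes no claim about a non-analytic interior of the obstacle, or about components lying in the convex hull of the others. The density of the medium is constant in \eqref{1.5}, so transmission conditions with a jump of the normal derivative are not covered.
\end{remark}

\end{document}
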